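\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cS}{\mathcal S}
\newcommand{\bG}{\mathbf G}
\newcommand{\sm}{\smallsetminus}

\begin{document}
\title[Residual finiteness of Artin groups of FC type]{Residual finiteness of Artin groups of FC type and of virtual braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Artin groups of FC type are residually finite, and their standard parabolic subgroups are separable. This remains true if affine parabolic subgroups of type $\widetilde A$ are allowed. As a consequence, every virtual braid group is residually finite.
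\end{abstract}
\subjclass[2020]{Primary: 20F36, 20E26; Secondary: 20F65}
\keywords{Artin group, virtual braid group, residual finiteness, special cube complex}
\maketitle
\tableofcontents

\section{Introduction}

Bou-Rabee, Hagen and Patel \cite{BHP} carried Stallings' covering space proof of residual finiteness \cite{Sta} from free groups to right-angled Artin groups. Here we carry it to a class of Artin groups that includes all those of FC type.

We first fix notation. Let $(m_{st})$ be a Coxeter matrix on a finite set $S$. The \emph{Artin group} $A$ is generated by elements $\sigma_s$, $s\in S$, with a relation $\sigma_s\sigma_t\sigma_s\cdots=\sigma_t\sigma_s\sigma_t\cdots$, having $m_{st}$ letters on each side, whenever $m_{st}<\infty$. Adding the relations $\sigma_s^2=1$ gives the Coxeter group $W$. A subset $Y\subseteq S$ generates \emph{standard parabolic subgroups} $A_Y$ and $W_Y$. We call $Y$ \emph{complete} if $m_{st}<\infty$ for all $s,t\in Y$, \emph{spherical} if $W_Y$ is finite, and \emph{irreducible} if its Coxeter diagram is connected. The group $A$ is of \emph{FC type} if every complete subset is spherical. A subgroup is \emph{separable} if it is an intersection of subgroups of finite index.

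Our main result is proved in \S\ref{sec:artin}.

\begin{thm}\label{thm:artin}
Suppose that every irreducible complete subset of $S$ is either spherical or of affine type $\widetilde A_{k-1}$ for some $k\geq3$. Then $A$ is residually finite, and $A_Y$ is separable in $A$ for every $Y\subseteq S$. In particular, this holds for all Artin groups of FC type.
\end{thm}

Whether all Artin groups are residually finite is a long-standing question. Those of spherical type are linear \cite{CW,Dig}, and so are the right-angled ones. Residual finiteness is also known for even Artin groups of FC type \cite{BMP}, for Artin groups defined by forests \cite{BJP}, and for various two-dimensional Artin groups \cite{Jan,Gol}. The even case is helped by retractions onto the standard parabolic subgroups, which need not exist once some $m_{st}$ is odd. To our knowledge the general FC case was open.

Our second result is the reason for admitting affine subsets. The \emph{virtual braid group} $VB_n$ plays the role of the braid group in Kauffman's virtual knot theory \cite{Kau}.

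\begin{thm}\label{thm:vb}
The group $VB_n$ is residually finite for every $n$.
\end{thm}

\noindent
For $n=3$ this follows from \cite{BMVW}. We know of no earlier proof for $n\geq4$.

In \cite{BHP}, an element $g$ is separated from the identity in two moves. The convex hull of $\{v,gv\}$ is mapped to a compact complex in which $g$ is still visible, and the canonical completion of Haglund and Wise \cite{HW} then produces a finite cover. We keep this outline, but $A$ acts on its cube complex with infinite vertex stabilizers $A_T$, so the completion does not apply directly. We therefore replace the groups $A_T$ by finite quotients, deep enough for the convex hull to survive. The main work is to show that the resulting quotient of $A$ is virtually special. We do this by induction on the depth. Each step is a branched cover with convex branch loci, and the canonical completion is used to keep these loci away from a given pair of hyperplanes.

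Several ingredients are borrowed. The cube complex is that of Charney--Davis \cite{CD} and Godelle--Paris \cite{GP}, and the retractions between pure subgroups also appear in \cite{GP}. We use the completion in the form developed by Shepherd \cite{She}. Climbing a $p$-central series one layer at a time is an idea used for graphs of groups by Aschenbrenner and Friedl \cite{AF}. Goldman \cite{Gol} approaches two-dimensional Artin groups through quotients of their local groups. We also rely on Marin's theorem \cite{Mar} on pure Artin groups. Unlike \cite{BHP}, we obtain no useful bound on the index of the separating subgroup.

The plan is as follows. Section \ref{sec:background} describes the cube complexes and proves the version of the canonical completion that we need. Section \ref{sec:branched} contains the inductive step. Theorems \ref{thm:artin} and \ref{thm:vb} are proved in \S\ref{sec:artin} and \S\ref{sec:vb}.

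\section{Background}\label{sec:background}

Let $\cS$ be the set of complete subsets of $S$, including $\emptyset$. It is a flag complex. Put $\lk s=\{t\neq s: m_{st}<\infty\}$.

\subsection{Systems of groups}

\begin{defn}
A \emph{system} $\bG$ consists of groups $G_T$, $T\in\cS$, with $G_\emptyset=1$, and compatible inclusions $G_U\leq G_T$ for $U\subseteq T$, such that
\begin{equation}\label{eq:helly}
G_U\cap G_VG_{V'}=G_{U\cap V}\,G_{U\cap V'}\qquad\text{for all }U,V,V'\subseteq T\in\cS .
\end{equation}
\end{defn}

Taking $V'=\emptyset$ gives $G_U\cap G_V=G_{U\cap V}$. Let $G$ be the colimit of the $G_T$. For $Y\subseteq S$, let $G_Y\leq G$ be generated by the $G_U$ with $U\subseteq Y$.

The \emph{development} of $\bG$ is a cube complex $X$ with a cube $g[U,T]$ for each $g\in G$ and $U\subseteq T\in\cS$. This cube is determined by $U$, $T$ and the coset $gG_U$. Its faces are the cubes $g[U',T']$ with $U\subseteq U'\subseteq T'\subseteq T$. We write $g[T]$ for the vertex $g[T,T]$ and put $o=[\emptyset]$. The edge $g[U,U\cup t]$ has \emph{type} $t$. At $[T]$ there are \emph{upward} edges $[T,T\cup t]$ and \emph{downward} edges $h[T\sm t,T]$ with $h\in G_T$. Let $X_Y$ be the union of the cubes $g[U,T]$ with $g\in G_Y$ and $T\subseteq Y$.

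\begin{lem}\label{lem:cat0}
\begin{enumerate}
\item Each $G_T$ embeds in $G$, and $X$ is CAT(0).
\item $G_Y$ is the colimit of the $G_U$ with $U\subseteq Y$, and $X_Y$ is convex. An edge meeting $X_Y$ lies in $X_Y$ if and only if its type is in $Y$.
\item $G_Y\cap G_{Y'}=G_{Y\cap Y'}$ for all $Y,Y'\subseteq S$.
\end{enumerate}
\end{lem}

\begin{proof}
In the local development, the link of $[T]$ is the join of two complexes. One is the link of $T$ in $\cS$, which is flag. The other has a simplex for each coset $hG_U$ with $U\subsetneq T$, whose vertices are the cosets $hG_{T\sm t}$, $t\in T\sm U$. It is simplicial because $G_U\cap G_V=G_{U\cap V}$.

To see that it is flag, we check that finitely many pairwise intersecting cosets of subgroups $G_U$ have a common element. Three such cosets can be translated to $G_U$, $G_V$ and $gG_{V'}$ with $g\in G_U\cap G_VG_{V'}$. By \eqref{eq:helly}, $gG_{V'}$ meets $G_{U\cap V}$. For more cosets, replace two of them by their intersection and use induction. Gromov's link condition and \cite[Theorem II.12.28]{BH} now give (1).

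The development of the system $(G_U)_{U\subseteq Y}$ maps to $X$ by a local isometry, by the description of the links. A local isometry of CAT(0) cube complexes is an embedding with convex image, and (2) follows. If $g\in G_Y\cap G_{Y'}$, then a geodesic from $o$ to $go$ lies in $X_Y\cap X_{Y'}$. All its edges have types in $Y\cap Y'$, so it lies in $X_{Y\cap Y'}$. This gives (3).
\end{proof}

Two distinct edges at $[T]$, of types $s$ and $t$, span a square except in the following cases:
\begin{enumerate}
\item[(O1)] both are upward and $m_{st}=\infty$;
\item[(O2)] they are $h[T\sm s,T]$ and $h'[T\sm t,T]$ with $h^{-1}h'\notin G_{T\sm s}G_{T\sm t}$.
\end{enumerate}
Let $H_t$ be the hyperplane dual to $[\emptyset,\{t\}]$. Its dual edges are the $g[U,U\cup t]$ with $g\in G_{\lk t}$ and $U\subseteq\lk t$. Thus $gH_t=g'H_t$ exactly when $gG_{\lk t}=g'G_{\lk t}$. If $gH_s$ crosses $g'H_t$, then $t\in\lk s$ and $gG_{\lk s}$ meets $g'G_{\lk t}$.

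\subsection{Special subgroups}

For the rest of this section the groups $G_T$ are finite.

\begin{defn}
A finite-index normal subgroup $N$ of $G$ is \emph{special} if
\[
G_T\cap G_{\lk s}\,G_{\lk t}\,N=G_{T\sm s}\,G_{T\sm t}\qquad\text{for all }s,t\in T\in\cS,
\]
where $s=t$ is allowed. The system is \emph{special} if $G$ has a special subgroup.
\end{defn}

Let $N$ have finite index in a special subgroup. Taking $s=t$ shows that $N\cap G_T\leq\bigcap_tG_{T\sm t}=1$. So $N$ acts freely and cocompactly on $X$. \emph{Label} each edge by the $N$-orbit of its hyperplane, and say that two labels \emph{cross} if they contain crossing hyperplanes. Comparing (O1) and (O2) with the description of the hyperplanes gives:
\begin{enumerate}
\item[(S1)] distinct edges at a vertex have distinct labels;
\item[(S2)] two edges at a vertex whose labels cross span a square.
\end{enumerate}
Edges are oriented by inclusion, and no two hyperplanes of the same type cross. Hence $N\backslash X$ is a compact special cube complex in the sense of \cite{HW}. We use two consequences.

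First, $N$ embeds in a right-angled Artin group \cite{HW}, so it is residually finite. Second, $N$ is good in the sense of Serre \cite{Sch,MZ}. In particular, \emph{every central extension of $N$ by a finite abelian group splits over a finite-index subgroup of $N$}.

\subsection{Canonical completion}

We continue to assume that $N$ has finite index in a special subgroup. The next two lemmas are known in essence \cite{HW,She}, and we include the short proofs.

\begin{lem}\label{lem:completion}
Let $C\subseteq X$ be a convex subcomplex, and let $B\leq N$ act cocompactly on $C$. There is a subgroup $M$ with $B\leq M\leq N$ and $[N:M]\leq|B\backslash C^{(0)}|$, and a retraction $\rho\colon M\to B$, such that:
\begin{enumerate}
\item if $m\in M$ and $mC\cap C\neq\emptyset$, then $m\in B$;
\item if an edge meets $C$, and an $M$-translate of its hyperplane is dual to an edge of $C$, then the edge lies in $C$.
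\end{enumerate}
\end{lem}

\begin{proof}
For a label $\gamma$, let $\tau_\gamma$ be the involution of $C^{(0)}$ that exchanges the ends of each edge of $C$ labelled $\gamma$ and fixes all other vertices. It is well defined by (S1), and it commutes with $B$.

Suppose that $\gamma$ and $\gamma'$ cross. By (S2) and convexity, two edges of $C$ with these labels at a common vertex span a square of $C$. So along an edge of $C$ labelled $\gamma$, either both ends have an edge of $C$ labelled $\gamma'$, and these edges are opposite in a square, or neither end has one. The same holds with $\gamma$ and $\gamma'$ exchanged. Hence $\tau_\gamma$ and $\tau_{\gamma'}$ commute.

An edge path in $X$ determines a permutation of $C^{(0)}$, obtained by applying the involutions of its labels in order. Since $X$ is simply connected, the permutation depends only on the endpoints of the path. Fix a vertex $x$ of $C$. The paths from $x$ to $nx$ define a right action of $N$ on $C^{(0)}$ that commutes with $B$. Let $M$ be the stabilizer of $Bx\in B\backslash C^{(0)}$, and define $\rho$ by $x\cdot m=\rho(m)x$. Then $\rho$ is a homomorphism, and it is the identity on $B$.

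For a vertex $y$ of $X$, let $\psi(y)$ be the image of $x$ under a path from $x$ to $y$. Then $\psi$ is the identity on $C^{(0)}$, and
\begin{equation}\label{eq:psi}
\psi(my)=\rho(m)\psi(y)\qquad(m\in M).
\end{equation}
If $y$ and $my$ are vertices of $C$, this reads $my=\rho(m)y$, so $m=\rho(m)$. This proves (1).

Call an edge \emph{live} if its ends have different images under $\psi$. Since crossing labels give commuting involutions, opposite edges of a square are both live or both not. By \eqref{eq:psi}, $M$ preserves the set of live edges. An edge meeting $C$ is live exactly when it lies in $C$. This proves (2).
\end{proof}

\begin{lem}\label{lem:double}
Let $Y,Y'\subseteq S$, and let $B\leq N\cap G_Y$ and $B'\leq N\cap G_{Y'}$ have finite index in $G_Y$ and $G_{Y'}$. Then $N$ has a finite-index subgroup $M$ with $M\cap G_YG_{Y'}\subseteq BB'$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:completion} to $X_Y$ and $B$, obtaining $M_0$. Now label edges by $M_0$-orbits of hyperplanes. Apply the construction again, inside $M_0$, to $X_{Y'}$ and $B'\cap M_0$ with $x=o$. This gives $M$, $\rho$ and $\psi$.

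By part (2) for $M_0$, an edge that meets $X_Y$ and has the same label as an edge of $X_Y$ lies in $X_Y$. By induction along paths from $o$, the map $\psi$ therefore sends vertices of $X_Y$ into $X_Y$.

Let $m=ab\in M$ with $a\in G_Y$ and $b\in G_{Y'}$. The vertex $y=ao$ lies in $X_Y$, and $m^{-1}y$ lies in $X_{Y'}$. By \eqref{eq:psi}, $\rho(m)m^{-1}y=\psi(y)\in X_Y$. Part (1) for $M_0$ gives $\rho(m)m^{-1}\in B$. Thus $m\in B\rho(m)\subseteq BB'$.
\end{proof}

\section{Branched covers}\label{sec:branched}

This section shows that specialness lifts through abelian extensions which split into convex pieces.

\begin{defn}\label{def:colouring}
Suppose that each $G_T$ acts on an abelian group $L_T$, and that there are compatible $G_U$-equivariant inclusions $L_U\leq L_T$ for $U\subseteq T$. A \emph{colouring} consists of finite $G_T$-sets $E_T$ and decompositions $L_T=\bigoplus_{c\in E_T}L_c$ with $gL_c=L_{gc}$. We require compatible equivariant inclusions $E_U\subseteq E_T$ under which the summands agree, and that $E_U\cap E_V=E_{U\cap V}$ for $U,V\subseteq T$. Summands may be zero.
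\end{defn}

\begin{prop}\label{prop:step}
Let $\bG'$ and $\bG$ be systems of finite groups, with compatible surjections $G'_T\to G_T$ whose kernels $L_T$ are abelian and admit a colouring. If $\bG$ is special, then so is $\bG'$.
\end{prop}

Let $K$ be the kernel of the map $G'\to G$, which we write as $g\mapsto\bar g$. Then $K$ acts on the development $X'$ of $\bG'$ with quotient $X$. The stabilizer in $K$ of $g[U,T]$ is $gL_Ug^{-1}$. These stabilizers are abelian, so the lifts of a cube $\sigma$ of $X$ have canonically isomorphic stabilizers. Call this group $L_\sigma$. It is the sum of subgroups indexed by a set $E(\sigma)$ of colours, and $E(\sigma)\subseteq E(\tau)$ when $\tau$ is a face of $\sigma$.

The pairs $(\sigma,c)$ with $c\in E(\sigma)$ are the cubes of a cube complex lying over $X$. We call its components \emph{sheets}. The group $G$ permutes the sheets. It has finitely many orbits of pairs, so the stabilizer of a sheet acts on it cocompactly.

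\begin{lem}\label{lem:sheets}
Each sheet $Z$ embeds in $X$ as a convex subcomplex. The summands along $Z$ are canonically identified with a single group $L_Z$. There is a $G'$-equivariant homomorphism $\theta\colon K\to\bigoplus_ZL_Z$ that restricts on each $L_\sigma$ to the inclusion of $\bigoplus_{Z\supseteq\sigma}L_Z$.
\end{lem}

\begin{proof}
The cubes of $X$ at $[T]$ are the $h[U,T']$ with $h\in G_T$ and $U\subseteq T\subseteq T'$. The colour set of such a cube is
\[
hE_U=E_T\cap\bigcap_{t\in T\sm U}hE_{T\sm t},
\]
which is the intersection of the colour sets of its edges at $[T]$. So $Z\to X$ is a local isometry, and hence an embedding with convex image. In particular $Z$ is simply connected, and the summands along it form a constant coefficient system.

Both $X'$ and $X=K\backslash X'$ are contractible. The equivariant homology spectral sequence \cite[VII.7]{Bro} therefore identifies $H_1(K)$ with $H_0(X;\{L_\sigma\})=\bigoplus_ZL_Z$. Let $\theta$ be the abelianization map.
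\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $N$ be a special subgroup of $G$. Fix $s,t\in T\in\cS$ and an element $g\in G'_T$ outside $G'_{T\sm s}G'_{T\sm t}$. There are finitely many such choices. So it suffices to find a finite-index normal subgroup $N'$ of $G'$ with $g\notin G'_{\lk s}G'_{\lk t}N'$.

If $\bar g\notin G_{T\sm s}G_{T\sm t}$, take the preimage of $N$. Otherwise, multiply $g$ on the left by an element of $G'_{T\sm s}$ and on the right by an element of $G'_{T\sm t}$, so that $g\in L_T$. Since $g\notin L_{T\sm s}+L_{T\sm t}$, it has a nonzero component $g_c$ of some colour $c\notin E_{T\sm s}\cup E_{T\sm t}$. Let $Z$ be the sheet through $([T],c)$. The edges $[T\sm s,T]$ and $[T\sm t,T]$ meet $Z$ but do not lie in it. They are dual to $H_s$ and $H_t$.

\smallskip
\emph{Step 1: a homomorphism that detects $g$.}
Let $B\leq N$ consist of the elements that stabilize the sheet $Z$ and act trivially on $L_Z$. It acts cocompactly on $Z$. Let $M$ be given by Lemma \ref{lem:completion}. Then distinct $M$-translates of $Z$ are disjoint, the stabilizer of $Z$ in $M$ is $B$, and no $M$-translate of $Z$ contains an edge dual to $H_s$ or $H_t$.

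Each $L_{mZ}$ with $m\in M$ is canonically identified with $L_Z$. Adding up the components of $\theta$ at these sheets gives a surjection $\theta_Z\colon K\to L_Z$. It is invariant under conjugation by the preimage $M'$ of $M$, and $\theta_Z(g)=g_c\neq0$.

The group $M'/\ker\theta_Z$ is a central extension of $M$ by $L_Z$. Since $M$ is good, it splits over a finite-index subgroup $M_1\leq M$. Equivalently, $\theta_Z$ extends to a homomorphism
\[
\chi\colon M_1'\longrightarrow L_Z,
\]
where $M_1'$ is the preimage of $M_1$ in $G'$.

\smallskip
\emph{Step 2: the restriction of $\chi$ to the hyperplane stabilizers.}
By Lemma \ref{lem:cat0}(2), $K\cap G'_{\lk s}$ is generated by the subgroups $aL_Ua^{-1}$ with $a\in G'_{\lk s}$ and $U\subseteq\lk s$. Such a subgroup is the stabilizer in $K$ of the edge $a[U,U\cup s]$. The image of this edge in $X$ is dual to $H_s$, so it lies in no $M$-translate of $Z$. Hence $\chi$ vanishes on $K\cap G'_{\lk s}$.

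It follows that $\chi$ induces a homomorphism $M_1\cap G_{\lk s}\to L_Z$. Let $B_s$ be its kernel, and define $B_t$ in the same way. If $a\in G'_{\lk s}$ and $\bar a\in B_s$, then $\chi(a)=0$, and likewise for $t$.

\smallskip
\emph{Step 3: separation.}
Lemma \ref{lem:double} gives a finite-index subgroup $M_2\leq G$ with $M_2\cap G_{\lk s}G_{\lk t}\subseteq B_sB_t$. Let $N'$ be a finite-index normal subgroup of $G'$ that lies in $\ker\chi$ and maps into $M_2$.

Suppose that $g=abn$ with $a\in G'_{\lk s}$, $b\in G'_{\lk t}$ and $n\in N'$. Then $\bar a\bar b=\bar n^{-1}\in M_2$, so $\bar a\bar b=b_sb_t$ with $b_s\in B_s$ and $b_t\in B_t$. By Lemma \ref{lem:cat0}(3), the element $b_s^{-1}\bar a=b_t\bar b^{-1}$ lies in $G_{\lk s\cap\lk t}$. Lift it to $z\in G'_{\lk s\cap\lk t}$. Then $az^{-1}\in G'_{\lk s}$ maps to $b_s$, and $zb\in G'_{\lk t}$ maps to $b_t$. Therefore
\[
\chi(g)=\chi(az^{-1})+\chi(zb)+\chi(n)=0,
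\]
which contradicts $\chi(g)=g_c\neq0$.
\end{proof}

\section{Artin groups}\label{sec:artin}

In this section $S$ satisfies the hypothesis of Theorem \ref{thm:artin}, and \emph{affine} means irreducible of type $\widetilde A_{k-1}$ with $k\geq3$. Every $T\in\cS$ is a union of commuting components, each spherical or affine. Proper subsets of an affine set are spherical.

If $T$ is affine and $|T|=k$, then $W_T=\Lambda\rtimes\Sym(k)$ acts on $\mathbb E=\{y\in\mathbb R^k:\sum y_j=0\}$, where $\Lambda=\Z^k\cap\mathbb E$. The walls are given by $y_i-y_j\in\Z$. Let $\Lambda^*$ be the lattice of $y\in\mathbb E$ with all $y_i-y_j\in\Z$, so that $k\Lambda^*\leq\Lambda\leq\Lambda^*$.

Put $r=(|S|+1)!$, let $q$ be a large prime, and put $\ell=qr$. For $T\in\cS$, let $\Theta_T\leq\Theta^*_T\leq W_T$ be the products, over the affine components of $T$, of the lattices $\ell\Lambda$ and $\ell\Lambda^*$. Define finite groups
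\[
F_T=W_T/\Theta_T,\qquad F^*_T=W_T/\Theta^*_T .
\]
For $A$ of FC type, both are simply $W_T$.

\subsection{The Coxeter quotient}

Let $\Phi=\Phi^+\sqcup\Phi^-$ be the root system of the geometric representation of $W$, with simple roots $\alpha_s$. Let $\Phi_Y$ be the set of roots of $W_Y$, that is, the roots supported on $Y$. Put $\Inv(w)=\Phi^+\cap w\Phi^-$.

\begin{lem}\label{lem:inv}
We have $w\in W_YW_{Y'}$ if and only if $\Inv(w)\subseteq\Phi_Y\cup w\Phi_{Y'}$.
\end{lem}

\begin{proof}
If $w=xy$ with $x\in W_Y$ and $y\in W_{Y'}$, then $\Inv(w)\subseteq\Inv(x)\cup x\Inv(y)$, and $x\Phi_{Y'}=w\Phi_{Y'}$.

Conversely, write $w=xdy$ with lengths adding, where $x\in W_Y$, $y\in W_{Y'}$ and $d$ is the shortest element of $W_YwW_{Y'}$. Suppose that $d\neq1$, and let $s$ be the first letter of a reduced word for $d$. Then $x\alpha_s\in\Inv(w)$. By minimality of $d$, we have $s\notin Y$ and $sd\notin dW_{Y'}$. Hence $x\alpha_s\notin\Phi_Y\cup w\Phi_{Y'}$.
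\end{proof}

\begin{prop}\label{prop:base}
If $q$ is large enough, then $(F_T)_{T\in\cS}$ is a special system.
\end{prop}

\begin{proof}
\emph{Step 1: $(F_T)$ and $(F^*_T)$ are systems.}
This can be checked on each component of $T$. The maps $F_U\to F_T$ and $F_U^*\to F_T^*$ are injective because finite subgroups meet lattices trivially. Condition \eqref{eq:helly} holds in $W$ by Lemma \ref{lem:inv}, since $\Inv(u)\subseteq\Phi_U$ for $u\in W_U$. This settles the spherical case.

If $T$ is affine and one of $U,V,V'$ equals $T$, then \eqref{eq:helly} is trivial. Otherwise $W_U$, $W_V$ and $W_{V'}$ are finite. For large $q$, a congruence $u\equiv vv'$ modulo $\Theta_T^*$ between their elements is then an equality in $W$.

\smallskip
\emph{Step 2: a finite quotient of $W$.}
Let $R$ be the ring generated by the numbers $2\cos(\pi/m_{st})$. It is a free $\Z$-module of finite rank, and $W$ preserves $R^S\supseteq\Phi$. Write $\bar\beta$ for the class of a root $\beta$ modulo $qR^S$. It is nonzero, because $\beta$ is a $W$-translate of a basis vector. Let $\bar R_Y$ be the submodule of $(R/qR)^S$ supported on $Y$.

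Let $J$ be the $\Z/r$-module generated by symbols $[\bar\beta]$, with relations $[-\bar\beta]=-[\bar\beta]$. It is free, with one generator for each pair $\pm\bar\beta$. Put
\[
\kappa(w)=\sum_{\beta\in\Inv(w)}[\bar\beta]\in J .
\]
Then $\kappa(ww')=\kappa(w)+w\kappa(w')$. So the elements $n$ that act trivially modulo $q$ and satisfy $\kappa(n)=0$ form a finite-index normal subgroup $N$ of $W$.

Let $T$ be affine and put $\delta=\sum_{s\in T}\alpha_s$. The roots in $\Phi_T$ fall into parallel classes $\{\alpha+j\delta:j\in\Z\}$. Two of these roots are congruent modulo $q$ exactly when they differ by a multiple of $q\delta$. For $w\in W_T$, let $\mu_\alpha(w)$ be the signed number of walls in the class of $\alpha$ that separate the fundamental chamber from its image under $w$. These walls are consecutive, and they contribute to $\kappa(w)$ with the same sign.

An element of $\ell\Lambda^*$ has all $\mu_\alpha$ divisible by $qr$, so $\kappa$ vanishes on it. It is also the $q$-th power of a translation $u\in\Lambda$. We have $(u-1)^3=0$, because $u-1$ maps $\mathbb R^S$ into $\mathbb R^T$, maps $\mathbb R^T$ into $\mathbb R\delta$, and kills $\delta$. Hence $u^q\equiv1$ modulo $q$. This shows that $\Theta_T^*\leq N$ for all $T\in\cS$.

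\smallskip
\emph{Step 3: $(F^*_T)$ is special.}
The colimit of this system is the quotient of $W$ by the normal closure of the $\Theta_T^*$. The image of $N$ in it is special once we show that
\begin{equation}\label{eq:base}
W_T\cap W_YW_{Y'}N\subseteq W_{Y\cap T}\,W_{Y'\cap T}\,\Theta^*_T\qquad(T\in\cS,\ Y,Y'\subseteq S).
\end{equation}
Let $w=xyn$ belong to the left side. Since $\kappa(w)=\kappa(x)+x\kappa(y)$,
\begin{equation}\label{eq:supp}
\text{every $\bar\beta$ occurring in $\kappa(w)$ lies in $\bar R_Y\cup w\bar R_{Y'}$.}
\end{equation}
Roots from different components of $T$ are not congruent, so \eqref{eq:supp} holds for each factor of $w$. It therefore suffices to treat irreducible $T$ and an element $w\in W_T$ satisfying \eqref{eq:supp}. We may assume that $T$ lies in neither $Y$ nor $Y'$.

Suppose first that $w$ belongs to a finite set that does not depend on $q$. For large $q$, the roots in $\Inv(w)$ are pairwise non-congruent, even up to sign. Moreover, reduction modulo $q$ kills no nonzero coordinate of $\beta$ or $w^{-1}\beta$ for $\beta\in\Inv(w)$. Then \eqref{eq:supp} gives $\Inv(w)\subseteq\Phi_{Y\cap T}\cup w\Phi_{Y'\cap T}$, and Lemma \ref{lem:inv} gives $w\in W_{Y\cap T}W_{Y'\cap T}$. This covers spherical $T$.

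Now let $T$ be affine. A parallel class reduces to $q$ vectors modulo $q$. At most one of them lies in $\bar R_Y$, as one sees from the coordinate at an element of $T\sm Y$. Likewise at most one lies in $w\bar R_{Y'}$. Write $|\mu_\alpha(w)|=qa+b$ with $0\leq b<q$. Up to sign, $b$ of the $q$ vectors have coefficient $a+1$ in $\kappa(w)$, and the others have coefficient $a$. By \eqref{eq:supp}, all but at most two of these coefficients vanish modulo $r$. So either $b\leq2$ and $r\mid a$, or $b\geq q-2$ and $r\mid a+1$. In both cases $\mu_\alpha(w)$ is within $2$ of a multiple of $\ell$.

Multiplying $w$ on the left by an element of $\ell\Lambda^*\leq N$ preserves \eqref{eq:supp}. In this way we arrange that $|\mu_\alpha(w)|\leq2$ for the $k-1$ classes given by $y_i-y_{i+1}$. Then $w$ lies in a finite set independent of $q$, and the previous case applies. This proves \eqref{eq:base}.

\smallskip
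\emph{Step 4: $(F_T)$ is special.}
The kernel of $F_T\to F^*_T$ is the direct sum of the groups $\ell\Lambda^*/\ell\Lambda$ over the affine components of $T$. Taking $E_T$ to be the set of these components gives a colouring. Now apply Proposition \ref{prop:step}.
\end{proof}

\subsection{Pure subgroups}

Fix $q$ as in Proposition \ref{prop:base}, and fix any prime $p$. Let $P_T$ be the kernel of $A_T\to F_T$. The groups $A_U$ embed in $A_T$ \cite{vdL}, and $P_T\cap A_U=P_U$.

\begin{lem}\label{lem:pure}
Let $T\in\cS$ and $U,V\subseteq T$.
\begin{enumerate}
\item $P_T$ is finitely generated and residually a finite $p$-group.
\item The $F_T$-modules $H_1(P_T;\Fp)$ have a colouring, with colour sets $E_T$.
\item There is a retraction $\rho_U\colon P_T\to P_U$ with $\rho_U(P_V)\leq P_{U\cap V}$. On homology it kills the summands whose colours are not in $E_U$.
\item For $g\in F_T$, we have $E_U\cap gE_V=hE_{U'}$ for some $h\in F_U$ and $U'\subseteq U$.
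\end{enumerate}
\end{lem}

\begin{proof}
All the groups involved are direct products over the components of $T$, and we take $E_T$ to be the disjoint union of the colour sets of the components. So we may assume that $T$ is irreducible. Put $k=|T|$.

If $T$ is spherical, let $\mathbb T=\C^k$ be the complexified reflection representation and let $\mathcal A$ be its set of reflecting hyperplanes. If $T$ is affine, the coordinates $z_j=\exp(2\pi iy_j/\ell)$ identify $(\mathbb E\otimes\C)/\ell\Lambda$ with
\[
\mathbb T=\{z\in\C^k:z_1\cdots z_k=1\}.
\]
The walls become the intersections of $\mathbb T$ with the linear hyperplanes $z_i=\zeta z_j$, where $\zeta^\ell=1$. Let $\mathcal A$ be the set of these hyperplanes. Each meets $\mathbb T$ in a connected hypersurface, since $k\geq3$.

In both cases $F_T$ acts linearly on $\C^k$, preserving $\mathbb T$ and $\mathcal A$. Put $\Omega=\mathbb T\sm\bigcup\mathcal A$. The standard description of Artin groups as fundamental groups of orbit spaces \cite{Bri,Ngu,vdL} gives $P_T=\pi_1(\Omega)$, with base point in the fundamental chamber. For spherical $U\subseteq T$, choose a point $x_U$ of the closed chamber whose stabilizer in $W_T$ is $W_U$. Then $P_U$ is the fundamental group of the part of $\Omega$ in a small ball about $x_U$, joined to the base point through the chamber.

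Let $E_U\subseteq\mathcal A$ be the set of hyperplanes through $x_U$. They correspond to the reflections of $W_U$. A hyperplane through both $x_U$ and $x_V$ comes from a single wall containing both points. (In the affine case this is because $y_i-y_j$ varies by at most $1<\ell$ on the chamber.) Hence $E_U\cap E_V=E_{U\cap V}$.

(1) The group $P_T$ has finite index in $A_T$, so it is finitely generated. By Gruenberg's theorem it suffices to show that it is residually torsion-free nilpotent. For spherical $T$ this is Marin's theorem \cite{Mar}. For affine $T$, consider the complement in $\C^k$ of $\bigcup\mathcal A$ and the coordinate hyperplanes. This arrangement is of fibre type, so the fundamental group of its complement is residually torsion-free nilpotent \cite{FR}. The homogeneous function $z_1\cdots z_k$ fibres this complement over $\C^*$ with fibre $\Omega$, so $P_T$ is a subgroup.

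(2) Each $c\in\mathcal A$ has a meridian class $t_c\in H_1(\Omega;\Fp)$. The winding number of a linear form defining $c$ is a functional $\omega_c$, and $\omega_c(t_{c'})$ is $1$ for $c=c'$ and $0$ otherwise. Thus
\[
H_1(\Omega;\Fp)=\bigoplus_{c\in\mathcal A}\Fp t_c\ \oplus\ \bigcap_{c\in\mathcal A}\ker\omega_c ,
\]
and $F_T$ respects this decomposition. For spherical $T$ the last summand is zero and $E_T=\mathcal A$. For affine $T$ we give the last summand one further colour $\infty$ and put $E_T=\mathcal A\cup\{\infty\}$. The inclusions $P_U\leq P_T$ send meridians to meridians, so this is a colouring.

(3) Let $\rho_T$ be the identity, and suppose that $U\neq T$. Let $\Omega_U$ be the complement in $\C^k$ of the hyperplanes in $E_U$. These all contain the complex line through $x_U$, which in the affine case is transverse to $\mathbb T$. Contracting towards $x_U$ therefore shows that $P_U\to\pi_1(\Omega_U)$ is an isomorphism. The inclusion $\Omega\subseteq\Omega_U$ now induces a retraction $\rho_U$. The homology of $\Omega_U$ is detected by the $\omega_c$ with $c\in E_U$, so $\rho_U$ kills all the other summands.

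The claim about $P_V$ is clear for $V=T$. Otherwise, the restriction of $\rho_U$ to $P_V$ factors through the fundamental group of a small ball about $x_V$ with only the hyperplanes in $E_U\cap E_V=E_{U\cap V}$ removed. The subgroup $P_{U\cap V}$ of $P_V$ maps onto this group. Hence $\rho_U(P_V)=\rho_U(P_{U\cap V})=P_{U\cap V}$.

(4) We may assume that $U$ and $V$ are proper subsets of $T$. Then $E_U\cap gE_V$ is the set of hyperplanes in $E_U$ that contain the point $gx_V$. The arrangement $E_U$ is the reflection arrangement of $W_U$ acting on $\C^k$. (In the affine case, use the coordinates $z_j/z_j(x_U)$, which $W_U$ permutes.) The hyperplanes through any given point are those of a parabolic subgroup $hW_{U'}h^{-1}$ of $W_U$.
\end{proof}

\subsection{The tower of quotients}

For a finitely generated group $P$, let $P=D_1(P)\geq D_2(P)\geq\cdots$ be its Zassenhaus filtration at $p$; see \cite[Chapters 11 and 12]{DDMS}. Its terms have finite index and are preserved by all homomorphisms. They intersect trivially if $P$ is residually a finite $p$-group. The sum $\bigoplus_nD_n(P)/D_{n+1}(P)$ is a restricted Lie algebra over $\Fp$, generated by its degree one part $H_1(P;\Fp)$.

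Put $D_\infty(P)=1$, and for $1\leq n\leq\infty$ define
\[
G_{n,T}=A_T/D_n(P_T).
\]
Thus $G_{1,T}=F_T$ and $G_{\infty,T}=A_T$. The retractions show that $D_n(P_T)\cap P_U=D_n(P_U)$, so $G_{n,U}$ embeds in $G_{n,T}$.

\begin{lem}\label{lem:tower}
\begin{enumerate}
\item For $1\leq n\leq\infty$, the groups $G_{n,T}$ form a system $\bG_n$.
\item For $U,V\subseteq T\in\cS$, we have $\bigcap_{n<\infty}A_UA_VD_n(P_T)=A_UA_V$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $u=vv'$ in $G_{n,T}$, with $u\in G_{n,U}$, $v\in G_{n,V}$ and $v'\in G_{n,V'}$. Since $(F_T)$ satisfies \eqref{eq:helly}, we may multiply $u$ on the left by an element of $G_{n,U\cap V}$ and on the right by one of $G_{n,U\cap V'}$ so that $u$ dies in $F_T$. The images of $v$ and $v'$ then lie in $F_V\cap F_{V'}=F_{V\cap V'}$. Moving an element of $G_{n,V\cap V'}$ from $v$ to $v'$, we may assume that they die in $F_T$ too. The map $\rho_U$ descends to $P_T/D_n(P_T)$, and
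\[
u=\rho_U(v)\rho_U(v')\in G_{n,U\cap V}\,G_{n,U\cap V'} .
\]

(2) Let $g$ lie in the intersection. After multiplying by elements of $A_U$ and $A_V$, we may assume that $g\in P_T$. As in (1), for each $n$ we have $g\equiv uv$ modulo $D_n(P_T)$ with $u\in P_U$ and $v\in P_V$. Put $g_1=\rho_U(g)^{-1}g$. Then $g_1\equiv\rho_U(v)^{-1}v\in P_V$, and so $g_1\equiv\rho_V(g_1)$. This holds for every $n$. By Lemma \ref{lem:pure}(1), $g_1\in P_V$.
\end{proof}

\begin{prop}\label{prop:tower}
The system $\bG_n$ is special for every finite $n$.
\end{prop}

\begin{proof}
The case $n=1$ is Proposition \ref{prop:base}. By Proposition \ref{prop:step} and induction, it suffices to colour the kernels $L_T=D_n(P_T)/D_{n+1}(P_T)$ of the maps $G_{n+1,T}\to G_{n,T}$.

Call the sets $gE_V$, with $g\in F_T$ and $V\subseteq T$, the \emph{flats} of $T$. By Lemma \ref{lem:pure}(4), an intersection of flats is a flat, and the flats of $T$ contained in $E_U$ are exactly the flats of $U$.

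The space $L_T$ is spanned by monomials $[v_1,\dots,v_i]^{[p^j]}$ with $ip^j=n$, where each of $v_1,\dots,v_i$ lies in a single summand of $H_1(P_T;\Fp)$. The \emph{support} of such a monomial is the smallest flat containing the colours of $v_1,\dots,v_i$. For a flat $f$, let $L_f$ be the span of the monomials with support $f$.

For a flat $f'=gE_V$, the conjugate of $\rho_V$ by a lift of $g$ is an endomorphism of $P_T$. On homology it fixes the summands with colours in $f'$ and kills the others. It therefore acts on $L_f$ as the identity if $f\subseteq f'$, and as zero otherwise. Distinct flats thus give distinct joint eigenspaces, and $L_T=\bigoplus_fL_f$.

The group $F_T$ permutes these summands as it permutes the flats, and $L_U$ is the sum of the $L_f$ with $f\subseteq E_U$. Finally, a flat lies in both $E_U$ and $E_V$ exactly when it lies in $E_{U\cap V}$. So the flats define a colouring.
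\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:artin}]
Let $G_n$ and $X_n$ be the colimit and the development of $\bG_n$. The presentation of $A$ shows that $G_\infty=A$. There are surjections $A\to G_n$ and equivariant type-preserving maps $X_\infty\to X_n$.

Let $Y\subseteq S$ and $g\in A\sm A_Y$. Let $C$ be the convex hull of $\{o,go\}$ in $X_\infty$. It is a finite complex, because only finitely many hyperplanes separate these two vertices.

Consider two distinct edges of $C$ at a common vertex. If they span a square, then that square lies in $C$, and their images in $X_n$ are distinct because their types differ. If they satisfy (O1), so do their images. If they satisfy (O2), then so do their images for all large $n$, by Lemma \ref{lem:tower}(2). There are finitely many pairs of edges to consider, and all links are flag. So for large $n$ the map $C\to X_n$ is a local isometry, and hence an embedding with convex image. Fix such an $n$.

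Choose a geodesic from $o$ to $go$. Since $g\notin A_Y$, it has an edge whose type is not in $Y$, by Lemma \ref{lem:cat0}(2). Its image in $X_n$ is again a geodesic, and it does not lie in the convex subcomplex $(X_n)_Y$. So its endpoint is not in $(X_n)_Y$. Thus the image of $g$ in $G_n$ lies outside the image $G_{n,Y}$ of $A_Y$.

By Proposition \ref{prop:tower}, $G_n$ has a special subgroup $N$. By Lemma \ref{lem:completion}, $B=N\cap G_{n,Y}$ is a retract of a finite-index subgroup of $N$. Since $N$ is residually finite, $B$ is closed in the profinite topology of $G_n$. So is $G_{n,Y}$, which is a finite union of cosets of $B$. Hence some finite quotient of $A$ separates $g$ from $A_Y$. The case $Y=\emptyset$ is residual finiteness.
\end{proof}

\section{Virtual braid groups}\label{sec:vb}

We use Rabenda's description of $VB_n$, for which see \cite{BCP}. There is a decomposition $VB_n=KB_n\rtimes\Sym(n)$, where $KB_n$ is the Artin group with generators $\delta_{ij}$, $1\leq i\neq j\leq n$, and relations
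\begin{align*}
\delta_{ij}\delta_{kl}&=\delta_{kl}\delta_{ij}&&(i,j,k,l\text{ distinct}),\\
\delta_{ij}\delta_{jk}\delta_{ij}&=\delta_{jk}\delta_{ij}\delta_{jk}&&(i,j,k\text{ distinct}).
\end{align*}

\begin{proof}[Proof of Theorem \ref{thm:vb}]
Draw $\delta_{ij}$ as an arrow from $i$ to $j$. Two generators satisfy no defining relation exactly when their arrows have the same head, have the same tail, or are opposite. So a complete set of generators is a disjoint union of directed paths and of directed cycles of length at least $3$, and generators in different pieces commute. A path of $k$ arrows has type $A_k$, and a cycle of $k$ arrows has type $\widetilde A_{k-1}$. By Theorem \ref{thm:artin}, $KB_n$ is residually finite. It has finite index in $VB_n$, so $VB_n$ is residually finite.
\end{proof}

\end{document}
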